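# Complexity of Toeplitz-plus-Diagonal Systems and of Stationary Time Series with Missing Observations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive definite Toeplitz systems can be solved in a nearly linear number of operations. No such solver is known once a diagonal matrix is added, or once rows and columns are deleted. These are the effects of heteroscedastic noise and of missing observations on the covariance of a stationary time series. We show that both problems are complete for sparse linear systems: either one has a nearly linear time solver if and only if all sparse systems do. The reduction is deterministic, enlarges the system by a polylogarithmic factor, and only doubles the bound on the condition number. Any polynomial improvement over conjugate gradients therefore transfers to general sparse least squares. The Toeplitz matrix does not depend on the entries of the encoded system, which is stored entirely in the pattern of missing values. We also show that two Gaussian likelihood evaluations give the absolute determinant of an arbitrary sparse matrix. Finally, the hardness of solving persists for a sum of seasonal effects and white noise with a vanishing fraction of values missing.

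## 1 Introduction

The covariance of $n$ consecutive observations of a stationary time series is a Toeplitz matrix $T$. Generalized least squares, best linear prediction and the Gaussian likelihood all require solving linear systems in this matrix. Owing to its low displacement rank, *superfast* algorithms do so in $O(n\log^2 n)$ arithmetic operations [1, 6].

Two common features of real data destroy this structure. Independent measurement errors of unequal variances turn the covariance into $T+D$, with $D$ diagonal. Missing observations turn it into the principal submatrix $T_\Omega$, where $\Omega$ is the set of observed times. Both matrices can still be multiplied by a vector using the fast Fourier transform, but their displacement rank can be of order $n$.

The absence of fast direct solvers for $T+D$ is noted by Ng and Pan [17], and the literature has concentrated on preconditioners for restricted families [8, 17]. For $T_\Omega$, the usual tools are preconditioned conjugate gradients and data augmentation [3, 19]. A recent study of gaps in gravitational wave data finds that the circulant preconditioner deteriorates as their number grows [7]. To our knowledge, it has remained open whether Toeplitz structure gives any worst-case advantage in these two problems beyond fast multiplication.

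General sparse systems are the natural benchmark. With $n$ nonzero entries and normal equations of condition number $\kappa$, classical iterations take about $n\sqrt\kappa$ operations. Following Peng and Vempala [18], Kelner [14] recently obtained about $n^2$ bit operations, with logarithmic dependence on $\kappa$. Lower bounds are known for algorithms that access the matrix only through products [11], but they do not apply to algorithms that read its entries.

Kyng and Zhang [15] showed that some structured classes, including truss stiffness matrices and two-commodity Laplacians, are as hard as general sparse systems. Similar results hold for Laplacians of simplicial complexes [12] and for discretized Maxwell equations [2]. These classes consist of sparse matrices whose graph or local coefficients can be designed, a freedom that stationarity removes. Moreover, these reductions allow the condition number to grow polynomially. They do not transfer an improvement from $n\kappa^{1/2}$ to, say, $n\kappa^{0.49}$.

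We prove that $T+D$ and $T_\Omega$ are as hard as general sparse least squares *at every condition number*. The proof uses one circulant projection $P$ for each problem size. Given a sparse matrix $A$, we construct a set $\Omega$ such that a block of $(P_\Omega+\delta I)^{-1}$ is spectrally equivalent to $(A^\top A+\delta I)^{-1}$ up to a polylogarithmic factor. This is possible because $P$ becomes a separable covariance when time is arranged on a multi-dimensional grid. Its null vectors can then be controlled one coordinate at a time.

A converse reduction shows that the three problems have the same complexity exponent. We also treat determinants, imputation and a seasonal model. As in [15], the results are reductions between problems, and we do not claim an unconditional superlinear lower bound.

## 2 Methodology

### 2.1 Problems and Model of Computation

We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|x\|_H^2=x^\top Hx$. The principal submatrix of $M$ on a set $\Omega$ is $M_\Omega$, and the matrix of its columns in $\Omega$ is $M_{\bullet\Omega}$.

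To *solve* a positive definite system $Hx=y$ to accuracy $\varepsilon\in(0,1/2]$ means to return $\widehat x$ with
$$\|\widehat x-H^{-1}y\|_H\le\varepsilon\|H^{-1}y\|_H .$$
We consider three problems over the reals. Each has an integer *size* $n\ge2$ and an integer *condition bound* $\kappa\ge2$.

* **(P1) Sparse least squares.** $H=A^\top A+\kappa^{-1}I$, where $A$ has at most $n$ rows, columns and nonzero entries, and its absolute row and column sums are at most one.
* **(P2) Toeplitz plus diagonal.** $H=T+D$ has order $n$, where $T\succeq0$ is symmetric Toeplitz, $D\succeq0$ is diagonal, and $\kappa^{-1}I\preceq H\preceq I$.
* **(P3) Missing observations.** $H=T_\Omega$, where $T$ is symmetric Toeplitz of order $n$ and $\kappa^{-1}I\preceq T\preceq I$.

Inputs are rational numbers with a common denominator, and the numerators and denominator have at most $\nu$ bits. We count bit operations on a random access machine. The notation $\widetilde O$ hides fixed powers of $\nu+\log(n\kappa/\varepsilon)$, and $C$ denotes an absolute constant that may change between statements.

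A *selection* is a matrix formed by distinct rows of an identity matrix. For positive definite $M$ and $H$, we say that $M$ *preconditions* $H$ with factor $c\ge1$ if a known selection $R$ satisfies
$$c^{-1}H^{-1}\preceq RM^{-1}R^\top\preceq cH^{-1}.\tag{2.1}$$
This relation is transitive, and the factors multiply. It reduces a solve with $H$ to $O(c^2\log(1/\varepsilon))$ solves with $M$; see Section A.2.

In particular, (P1) covers every nonsingular sparse system. After rescaling $A$, choose $\kappa$ with $A^\top A\succeq\kappa^{-1}I$. Then $H$ preconditions the normal equations with factor two.

### 2.2 Motivation

Let $p_1,\dots,p_K$ be distinct primes with product $N$. As in Good's prime factor algorithm [13], the Chinese remainder theorem identifies the time axis $\mathbb Z_N$ with the grid
$$\Gamma=\mathbb Z_{p_1}\times\dots\times\mathbb Z_{p_K}.$$
A *line in direction $i$* is obtained by fixing all coordinates except the $i$-th. On the time axis, it is a residue class modulo $N/p_i$.

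Let $J_i$ average a vector over each line in direction $i$. The $J_i$ are commuting orthogonal projections. We define
$$P=\prod_{i=1}^K(I-J_i),\qquad P(t,t')=\prod_{i=1}^K\Big(\mathbb 1_{[p_i\,\mid\, t-t']}-\frac1{p_i}\Big).\tag{2.2}$$
Thus $P$ is an orthogonal projection, separable on $\Gamma$ and circulant on $\mathbb Z_N$. The entries of $NP$ are the classical Ramanujan sums.

The indicator of every line is a null vector of $P$. Take a family $\mathcal L$ of lines with union $W$, delete a set $Z\subset W$, and put $\Omega=W\setminus Z$. The null vector $\sum_{\ell\in\mathcal L}c_\ell\mathbb 1_\ell$ is supported on $\Omega$ exactly when
$$\sum_{\ell\in\mathcal L:\ t\in\ell}c_\ell=0\qquad\text{for all }t\in Z.\tag{2.3}$$
Lines therefore act as variables, and deleted points act as equations.

**Example 1.** For $N=15$, the lines $\{0,5,10\}$ and $\{0,3,6,9,12\}$ meet at time $0$. If that time is retained, the two lines give independent null vectors. If it is deleted, their coefficients must sum to zero.

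Two difficulties remain. An arbitrary system must be drawn in the grid with little waste of space. Also, $P_\Omega$ must have no further null vectors, even approximate ones. The latter will follow if $W$ occupies only a small fraction of every line outside $\mathcal L$.

The following notion records what each step of the construction preserves. A matrix $B$ *emulates* $A$ with *distortion* $L\ge1$ if there are a known selection $R$ and a matrix $E$ with $RE=I$ such that, for all $x$ and $z$,
$$\|Ex\|\le L\|x\|,\quad\|BEx\|\le L\|Ax\|,\quad\|ARz\|\le L\|Bz\|,\quad\|z-ERz\|\le L\|Bz\|.\tag{2.4}$$

### 2.3 Construction of the Observation Pattern

Fix integers $m\ge2$ and $b\ge\max(2,\log_2m)$. An *$(m,b)$-matrix* has at most $m$ rows and $m$ columns, at most $b$ nonzero entries in each row and column, and entries in $2^{-b}\mathbb Z\cap[-1,1]$.

Put $q=(8b)^5$. Take primes $p_1>\dots>p_k$ from $(q,2q]$ in decreasing order, stopping as soon as $p_2\cdots p_k\ge3mb^2$. Put $K=k+3$. Take distinct primes $p_{k+1},p_{k+2}$ in $(q^2,2q^2]$ and a prime $p_K$ in $(q^5,2q^5]$. We write
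$$\mathcal G=\prod_{i\le k}\mathbb Z_{p_i},\qquad\mathcal G'=\mathcal G\times\mathbb Z_{p_{k+1}}\times\mathbb Z_{p_{k+2}},\qquad\Gamma=\mathcal G'\times\mathbb Z_{p_K}.$$
A point of $\mathcal G'$ consists of a *position* in $\mathcal G$ and a two-dimensional *label*. The unit labels are $e_1$ and $e_2$.

Let $A$ be an $(m,b)$-matrix. We describe a matrix by listing its rows as linear forms. Section B.3 verifies that all the choices below are possible.

**Step 1: additions.** The reduction to three-term equations is folklore; see [15]. For each variable $x_{j,0}=x_j$ of $A$, introduce $x_{j,1},\dots,x_{j,b}$ and the rows
$$x_{j,t-1}-x_{j,t}-x_{j,t},\qquad 1\le t\le b.$$
When these vanish, $x_{j,t}=2^{-t}x_j$. By binary expansion, each row of $A$ is then a signed sum $\pm\xi_1\pm\dots\pm\xi_r$ of $r\le b(b+1)$ distinct variables $x_{j,t}$.

For this row, introduce variables $\sigma_0,\dots,\sigma_r$ and the row $\sigma_0$. For $1\le i\le r$, add the row $\sigma_i-\sigma_{i-1}-\xi_i$ if $\xi_i$ has a plus sign, and $\sigma_{i-1}-\sigma_i-\xi_i$ otherwise. Finally, replace the original row by $\sigma_r$.

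Call the result $B_1$. Each of its rows is one variable, the *head*, minus at most two variables, the *arguments*.

**Step 2: wires.** Give the variables of $B_1$ distinct positions in
$$\mathcal C=\{g\in\mathcal G:\ g_1=(g_2+\dots+g_k)\bmod p_1\},$$
where $g_i\in\{0,\dots,p_i-1\}$. Give all of them the label $0$.

For the $j$-th argument of each row, create a *wire* from the position of that argument to the position of the head. Route it as in Section A.1 along distinct positions $g^0,\dots,g^r$, with consecutive positions differing in one coordinate. Colour the wires greedily with $1,\dots,q^2$ so that no line of $\mathcal G$ meets two wires of the same colour.

For a wire of colour $a$, introduce variables at the points $(g^t,ae_j)$ and the rows
$$z_{(g^0,ae_j)}-z_{(g^0,0)},\qquad z_{(g^t,ae_j)}-z_{(g^{t-1},ae_j)}\quad(1\le t\le r).$$
In the original row, replace the argument by $z_{(g^r,ae_j)}$.

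Call the result $B_2$, and call the points of $\mathcal G'$ that carry variables *sites*. Each row is now a *star*
$$z_o-\sum_{s\in S}z_s,\qquad|S|\le2.$$
Here each $s\in S$ differs from $o$ in exactly one coordinate, and different elements of $S$ use different coordinates.

**Step 3: lines.** Let $\ell(o,s)$ be the line of $\mathcal G'$ through $o$ and $s$. The *footprint* of a star is $\{o\}\cup\bigcup_{s\in S}\ell(o,s)$. Colour the stars greedily with $1,\dots,q^5$ so that no line of $\mathcal G'$ meets the footprints of two stars of the same colour.

The family $\mathcal L$ consists of

* the *vertical* line $\{s\}\times\mathbb Z_{p_K}$ for every site $s$;
* the *horizontal* lines $\ell(o,s)\times\{a\}$, $s\in S$, for every star, where $a$ is its colour.

For each star of colour $a$, put the points $(o,a)$ and $(s,a)$, $s\in S$, into $Z$. The observation pattern is $\Omega=W\setminus Z$, where $W$ is the union of $\mathcal L$. We denote the matrix of the system (2.3) by $B_3$.

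## 3 Complexity Properties

Our first result shows that principal submatrices of the fixed projection $P$ reproduce every $(m,b)$-matrix, at all noise levels simultaneously. All proofs are in Appendix B.

**Theorem 1.** *The primes of Section 2.3 depend only on $(m,b)$ and satisfy*
$$K\le6+\frac{\log m}{\log b},\qquad N\le mb^C.$$
*For every $(m,b)$-matrix $A$, the construction takes at most $mb^C$ bit operations. It returns $\Omega\subset\mathbb Z_N$ with $|\Omega|\le N/b$ such that $P_{\bullet\Omega}$ emulates $A$ with distortion $b^C$. In particular, one selection $R$ satisfies*
$$b^{-2C}(A^\top A+\delta I)^{-1}\preceq R(P_\Omega+\delta I)^{-1}R^\top\preceq b^{2C}(A^\top A+\delta I)^{-1}\qquad\text{for all }\delta>0.\tag{3.1}$$

The distortion in (3.1) affects the number of solves, but not their conditioning. This leads to our main result.

**Theorem 2.** *An instance of (P1) with size $n$ and condition bound $\kappa$ can be solved deterministically with $\widetilde O(n)$ bit operations and $\widetilde O(1)$ calls to a solver for (P3). The calls have size $N\le n\log^C(n\kappa)$, condition bound $2\kappa$, inputs of $\widetilde O(1)$ bits, and accuracy $1/\widetilde O(1)$. The same holds with (P2) in place of (P3).*

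*In both cases, $T$ is a circulant matrix depending only on $n$ and $\kappa$. In (P2), the diagonal takes only two values.*

The converse holds as well.

**Proposition 1.** *An instance of (P2) or (P3) can be solved deterministically with $\widetilde O(n)$ bit operations and $\widetilde O(1)$ calls to a solver for (P1). The calls have size $O(n\log n)$, inputs of $\widetilde O(1)$ bits, and accuracy $1/\widetilde O(1)$. Their condition bound is $O(n^2\kappa^2)$ in general, and $O(\kappa\log^2n)$ if $T$ is circulant.*

**Corollary 1.** *Let $\alpha\ge1$ and $\beta\ge0$.*

1. *If (P2) or (P3) can be solved in time $\widetilde O(n^\alpha\kappa^\beta)$, then so can (P1).*
2. *If one of (P1), (P2), (P3) can be solved in time $\widetilde O(n^\alpha)$, then all three can.*
3. *With $T$ restricted to circulant matrices, the equivalence in part 2 holds for every bound $\widetilde O(n^\alpha\kappa^\beta)$.*

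For example, a nearly linear time solver for (P2) or (P3) would solve every dense $d\times d$ system of polynomial condition number in $\widetilde O(d^2)$ bit operations. A preconditioning scheme that always achieved $\widetilde O(n\kappa^{0.49})$ would give the same bound for general sparse least squares.

The Gaussian likelihood also contains a determinant. For this term the reduction is an exact identity.

**Theorem 3.** *Let $A$ be invertible, with at most $n$ nonzero entries, all in $2^{-\nu}\mathbb Z\cap[-1,1]$, where $n\ge2$ and $\nu\ge1$. In $n(\nu+\log_2 n)^C$ bit operations one can find $N\le n(\nu+\log_2 n)^C$ and sets $\Omega_1,\Omega_2\subset\mathbb Z_N$ of equal cardinality such that*
$$\frac{\det P_{\Omega_2}}{\det P_{\Omega_1}}=(\det A)^2.\tag{3.2}$$
*For $\delta>0$, let $\Lambda_j$ be the log-density of $\mathcal N(0,P_{\Omega_j}+\delta I)$ at the origin. Then*
$$\big|\Lambda_1-\Lambda_2-\log|\det A|\big|\le\delta\,(n\nu)^C(1+\|A^{-1}\|)^2.\tag{3.3}$$

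## 4 Application: Seasonal Time Series

The projection $P$ is an unusual covariance, and the series in Theorem 2 are observed at only a small fraction of the times. Neither feature is essential. Consider the stationary model
$$Y_t=\sum_{i=1}^K\zeta_{i,\;t\bmod(N/p_i)}+w_t,\qquad t=0,\dots,N-1,\tag{4.1}$$
where the seasonal effects $\zeta_{i,r}\sim\mathcal N(0,1/p_i)$ and the errors $w_t\sim\mathcal N(0,\kappa^{-1})$ are independent. Its covariance is
$$\Sigma=J_1+\dots+J_K+\kappa^{-1}I.$$

**Proposition 2.** *The reduction to (P3) in Theorem 2 can be carried out with $T=\Sigma/(K+1)$, where $K=O(\log n)$, and with at most a fraction $1/\log_2n$ of the values missing. The condition bound becomes $(K+1)\kappa$, and the required accuracy becomes $1/\widetilde O(\kappa)$.*

*For every fixed $\eta>0$, the number $K$ can be bounded in terms of $\eta$ alone, at the price of a factor $n^\eta$ in the size, the running time and the number of calls.*

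Hence, if missing values could be handled in nearly linear time for every fixed number of seasonal components, (P1) could be solved in time $\widetilde O(n^{1+\eta})$ for every $\eta>0$.

**Remark 1.** Imputing the missing values is just as hard. Completing observations $y$ on $\Omega$ by their conditional means gives the series $\widehat y=T_{\bullet\Omega}T_\Omega^{-1}y$. Therefore $T_\Omega^{-1}y$ is the restriction of $T^{-1}\widehat y$ to $\Omega$. For circulant $T$, this restriction is computed by fast Fourier transforms. In (P3), an imputation error of at most $\varepsilon\|y\|/\kappa$ gives a solve of accuracy $\varepsilon$.

## 5 Conclusions and Future Directions

With arbitrary noise variances or arbitrary gaps, solving with a stationary covariance is equivalent in the worst case to solving a general sparse system. A better guarantee must either restrict the covariance or the observation pattern, or improve sparse least squares in general.

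The results are asymptotic, and we have not optimized the large powers of the logarithm. The hard patterns are designed rather than random, so observations missing independently at random may be easier. It would also be interesting to find the smallest number of seasonal components for which (4.1) is hard. Finally, we have not shown that the converse reduction preserves the condition number when $T$ is not circulant.

## Appendix A: Computational Details

### A.1 Routing on a Product Grid

The following is the classical rearrangement argument for switching networks [5], in its form for Cartesian products [4]. We use the fact that a bipartite multigraph with $e$ edges and maximum degree $\Delta\ge2$ can be properly edge-coloured with $\Delta$ colours in $O(e\log\Delta)$ word operations [10].

**Lemma 1.** *Suppose that every position in $\mathcal G$ is the source of at most $\Delta$ wires and the target of at most $\Delta$ wires. The wires can be routed along simple paths of at most $2k$ positions, changing one coordinate per step, so that each position lies on at most $2k\Delta$ paths. This takes $|\mathcal G|(\Delta k\log|\mathcal G|)^{O(1)}$ bit operations.*

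*Proof.* We first show that every permutation $\pi$ of $\mathcal G$ is a composition of $2k-1$ permutations, each changing at most one coordinate. This is clear for $k=1$.

For $k>1$, write $\mathcal G=\mathbb Z_{p_1}\times\mathcal G''$. Form a bipartite multigraph on two copies of $\mathcal G''$, with an edge from the projection of $g$ to that of $\pi(g)$ for each $g$. It is $p_1$-regular, so its edges can be coloured by $\mathbb Z_{p_1}$.

In the first step, replace the first coordinate of $g$ by the colour of its edge. Each colour class is a permutation of $\mathcal G''$, which we realize within its slice in $2k-3$ steps by induction. In the last step, set the first coordinate to its target value. Every step is a bijection.

Now split the wires into $\Delta$ matchings by edge colouring, and extend each matching to a permutation. For each permutation, a position is occupied by one walk at each of $2k$ times. Erasing loops gives the required paths. The running time is dominated by the edge colourings. ∎

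### A.2 Iterative Refinement

**Lemma 2.** *Suppose that (2.1) holds with an integer $c$. A system $Hx=y$ can be solved to accuracy $\varepsilon$ in $O(c^2\log(1/\varepsilon))$ steps. Each step uses one product with $H$ and one solve with $M$ to accuracy $1/(4c^2)$. If $H$ has order $n$ and spectrum in $[1/\gamma,\gamma]$, the iterates need $O(\nu+\log(cn\gamma/\varepsilon))$ bits per entry.*

*Proof.* This is Richardson's iteration, started at $x=0$. Put $x^*=H^{-1}y$, $e=x^*-x$ and $r=y-Hx=He$. Compute an approximation $\widehat z$ of $z=M^{-1}R^\top r$, and replace $x$ by $x+c^{-1}R\widehat z$.

By (2.1), the update with $z$ in place of $\widehat z$ would multiply $\|e\|_H$ by at most $1-c^{-2}$. The upper bound in (2.1) also gives $\|Rv\|_H\le\sqrt c\,\|v\|_M$ for all $v$, and $\|z\|_M\le\sqrt c\,\|e\|_H$. Hence
$$c^{-1}\|R(\widehat z-z)\|_H\le\frac{\|e\|_H}{4c^2}.$$

Round the new iterate to a dyadic grid, with error at most $\varepsilon\|x^*\|_H/(4c^2)$ in the $H$-norm. The new error satisfies
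$$\|e^+\|_H\le\Big(1-\frac3{4c^2}\Big)\|e\|_H+\frac{\varepsilon}{4c^2}\|x^*\|_H,$$
which gives the number of steps. The bound on the precision follows since $2^{-\nu}\le\|y\|\le2^\nu\sqrt n$ for $y\ne0$. ∎

In our applications, products with $H$ are computed exactly in $\widetilde O(n)$ bit operations, using fast integer multiplication in the Toeplitz case.

### A.3 Factorization into Layers

A *layer* is a real matrix of norm at most one with at most four nonzero entries in each row and column. We call a matrix *layered* if it is a product of $O(\log n)$ layers with $O(n)$ rows and columns, whose entries can be computed to $b$ binary places in $n(b+\nu+\log n)^{O(1)}$ bit operations.

This class is closed under a bounded number of products, direct sums, transpositions and divisions by positive integers. It contains selections and $2^{-1/2}(I\ \ I)$.

**Lemma 3.**

1. *The matrix $A$ in (P1) is layered.*
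2. *If $T$ is symmetric Toeplitz of order $n$ and $\|T\|\le1$, then $T/(2n)$ is layered.*
3. *If, in addition, $T$ is circulant and positive semidefinite, then $T^{1/2}/\lambda$ is layered for an integer $\lambda=O(\log n)$.*

*Proof.* For part 1, write $A=XY$, with one intermediate coordinate for each nonzero entry $a_{ij}$. Its only entry in $Y$ is $|a_{ij}|^{1/2}$, in column $j$. Its only entry in $X$ is $\operatorname{sign}(a_{ij})|a_{ij}|^{1/2}$, in row $i$. The rows of $X$ have disjoint supports and norm at most one, and so do those of $Y^\top$.

To apply such a row $w$, pair the coordinates in its support, leaving at most one singleton. Apply to each group the corresponding part of $w$, normalized to unit length. Repeat with the vector of group norms. After $\lceil\log_2n\rceil$ rounds one coordinate remains, and we multiply it by $\|w\|$. Doing this for all rows in parallel gives layers whose entries are signed square roots of rational numbers. Zero rows are inserted in the last layer.

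For parts 2 and 3, let $S=(s_{|i-j|})$ be symmetric Toeplitz of order $n$. It is a corner of a circulant whose order is a power of two in $[2n,4n)$ and whose eigenvalues are values of
$$f(\theta)=\sum_{|r|<n}s_{|r|}e^{\mathrm ir\theta}.$$
The unitary Fourier matrix of that order is a product of a permutation and $O(\log n)$ unitary butterfly matrices. Each becomes a layer after separating real and imaginary parts. Thus $S/\lambda$ factors into $O(\log n)$ layers whenever $\lambda\ge\sup|f|$.

For $S=T$, we have $\sup|f|\le2n$. For the circulant $S=T^{1/2}$, with eigenvalues $\mu_j\in[0,1]$, we have
$$f(\theta)=\frac1n\sum_{j=0}^{n-1}\mu_j\,\mathcal D(\theta-2\pi j/n),\qquad\mathcal D(\theta)=\sum_{|r|<n}e^{\mathrm ir\theta}.$$
Since $|\mathcal D(\theta)|\le\min(2n,\pi/|\theta|)$ on $[-\pi,\pi]$, this gives $\sup|f|=O(\log n)$. The required values of $f$ are obtained by fast Fourier transforms and square roots at precision $O(b+\nu+\log n)$. ∎

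## Appendix B: Proofs of Formal Statements

### B.1 Basic Properties of Emulation

Part 3 of the next lemma is an instance of Nepomnyaschikh's fictitious space lemma [16].

**Lemma 4.**

1. *If $B$ emulates $A$ with distortion $L_1$, and $B'$ emulates $B$ with distortion $L_2$, then $B'$ emulates $A$ with distortion $2L_1L_2^2$.*
2. *Let $B=\begin{pmatrix}F&G\\F'&G'\end{pmatrix}$ with $G$ invertible, and let $\lambda\ge\max(1,\|B\|,\|G^{-1}\|)$. Then $B$ emulates $A=F'-G'G^{-1}F$ with distortion $2\lambda^2$.*
3. *If $B$ emulates $A$ with distortion $L$, then $B^\top B+\delta I$ preconditions $A^\top A+\delta I$ with factor $L^2$ for every $\delta>0$.*

*Proof.* For part 1, take $R=R_1R_2$ and $E=E_2E_1$. The first three inequalities in (2.4) hold with $L_1L_2$. The fourth follows from
$$z-ERz=(z-E_2R_2z)+E_2(I-E_1R_1)R_2z,$$
whose norm is at most $(L_2+L_1L_2^2)\|B'z\|$.

For part 2, write $z=(x,u)$, and put $Rz=x$ and $Ex=(x,-G^{-1}Fx)$. If $Bz=(r,r')$, then
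$$BEx=(0,Ax),\qquad Ax=r'-G'G^{-1}r,\qquad z-ERz=(0,G^{-1}r).$$
These identities and $\|E\|\le1+\lambda^2$ give (2.4).

For part 3, put $M=B^\top B+\delta I$ and $H=A^\top A+\delta I$. By (2.4), $\|Rz\|_H\le L\|z\|_M$ and $\|Ex\|_M\le L\|x\|_H$. Moreover,
$$y^\top RM^{-1}R^\top y=\sup_{z\ne0}\frac{(y^\top Rz)^2}{\|z\|_M^2}.$$
The Cauchy–Schwarz inequality bounds this above by $L^2y^\top H^{-1}y$. The choice $z=EH^{-1}y$ bounds it below by $L^{-2}y^\top H^{-1}y$. ∎

We apply part 2 when $B$ has one *defining row* for each new variable, and setting these rows to zero turns the other rows into those of $A$. The matrix $G$ then holds the coefficients of the new variables in the defining rows. We also use that the difference matrix $u\mapsto(u_1,u_2-u_1,\dots,u_r-u_{r-1})$ has an inverse of norm at most $r$.

### B.2 Thin Families of Lines

The next lemma is where separability of $P$ is used.

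**Lemma 5.** *Let $\mathcal L$ be a set of lines in $\Gamma$ with union $W$. Let $Z\subset W$ and $\Omega=W\setminus Z$, and let $B$ be the matrix of (2.3). Suppose that*

* *(a) every line $\ell\notin\mathcal L$ satisfies $|\ell\cap W|\le|\ell|/(2K)$;*
* *(b) every $\ell\in\mathcal L$ contains a point $t_\ell\in\Omega$ that lies on no other line of $\mathcal L$.*

*Then $P_{\bullet\Omega}$ emulates $B$ with distortion $3\lambda$, where $\lambda=(K\max_ip_i)^{1/2}$.*

*Proof.* Put $Uc=\sum_{\ell\in\mathcal L}c_\ell\mathbb 1_\ell$. Then $PU=0$, and bounding row and column sums gives $\|U\|\le\lambda$. Note that $Bc=(Uc)|_Z$. Define
$$Ec=(Uc)|_\Omega,\qquad Rz=(z(t_\ell))_{\ell\in\mathcal L}.$$
By (b), $RE=I$. We have $\|E\|,\|B\|\le\lambda$, and $PU=0$ gives $P_{\bullet\Omega}Ec=-P_{\bullet Z}Bc$. This proves the first two inequalities in (2.4).

Now extend $z\in\mathbb R^\Omega$ by zero to $\Gamma$, and write $z=Uc+e$ with $e$ orthogonal to the range of $U$. The vector $e$ is supported on $W$ and sums to zero on every line of $\mathcal L$. By the Cauchy–Schwarz inequality and (a),
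$$\|J_ie\|^2=\sum_{\ell}\frac{(\mathbb 1_\ell^\top e)^2}{|\ell|}\le\sum_{\ell}\frac{|\ell\cap W|}{|\ell|}\,\big\|e|_\ell\big\|^2\le\frac{\|e\|^2}{2K},$$
where both sums run over the lines in direction $i$ that are not in $\mathcal L$.

The $J_i$ are commuting projections, so simultaneous diagonalization gives $P\succeq I-\sum_iJ_i$. Consequently,
$$\|Pz\|^2=e^\top Pe\ge\tfrac12\|e\|^2.\tag{B.1}$$

Since $z$ vanishes on $Z$, we have $Bc=-e|_Z$. On $\Omega$, we have $z=Ec+e|_\Omega$. Therefore
$$BRz=-e|_Z+BR(e|_\Omega),\qquad z-ERz=(I-ER)(e|_\Omega).$$
Both vectors have norm at most $(1+\lambda)\|e\|$, which is at most $3\lambda\|Pz\|$ by (B.1). ∎

### B.3 Proof of Theorem 1

**Parameters.** We use the Chebyshev-type bound that $(x,2x]$ contains more than $x/(3\log2x)$ primes for every integer $x\ge2$. In particular, $(q,2q]$ contains at least $4b$ primes. Since $q^{4b-1}\ge3\cdot2^bb^2\ge3mb^2$, the required primes exist.

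The stopping rule gives $q^{k-2}<3mb^2\le mb^4$. Hence
$$K\le6+\frac{\log m}{\log b}\le6+b\le4b,\qquad N\le(2q)^2\cdot3mb^2\cdot(2q^2)^2\cdot2q^5\le mb^C.$$
Put $h=12kb$ and $h'=3bK(h+1)$. Then $h+1\le49b^2$ and $h'\le588b^4$, so
$$4k^2h<q,\qquad8Kh'<q.\tag{B.2}$$

**Step 1.** The matrix $B_1$ has at most $m(b+1)+m(b^2+b+1)\le3mb^2$ variables. Counted with multiplicity, each row contains at most three variables, and each variable occurs at most $b+3\le3b$ times. These two bounds remain true for $B_2$ and $B_3$, by the descriptions below. All three matrices thus have norm at most $3\sqrt b$.

Take all rows except the final rows $\sigma_r$ as defining rows. The matrix $G$ is block triangular with two diagonal blocks. The block of the variables $x_{j,t}$ is bidiagonal, with $-2$ on the diagonal and $0$ or $1$ below it, so its inverse has norm at most one. Up to the signs of its rows, the other block is a direct sum of difference matrices of order at most $2b^2$. Thus $\|G^{-1}\|\le b^C$, and $B_1$ emulates $A$ with distortion $b^C$ by Lemma 4(2).

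**Step 2.** The set $\mathcal C$ has $p_2\cdots p_k\ge3mb^2$ elements. Since $p_1$ is the largest of $p_1,\dots,p_k$, no two of them lie on a common line.

Each position is the source of at most $3b$ wires and the target of at most $6b$. By Lemma 1, it lies on at most $h$ paths. A path has at most $2k$ positions, and each shares a line with at most $2kq$ positions, itself included. A wire therefore conflicts with at most $4k^2qh<q^2$ wires, and the greedy colouring succeeds.

Colours are nonzero modulo $p_{k+1}$ and $p_{k+2}$, and wires of equal colour have disjoint simple paths. Hence different variables occupy different sites. The rows along a wire are stars with $|S|=1$. In a modified row of $B_1$, the $j$-th argument differs from the head exactly in the $j$-th label coordinate, so this row is also a star.

We claim that
$$\text{every line of }\mathcal G'\text{ contains at most }h+1\text{ sites.}\tag{B.3}$$
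A line in a label direction has a fixed position. It contains at most $h$ wire sites and one variable of $B_1$. A line in a position direction has a fixed label. If this label is $0$, the line contains at most one site. Otherwise its sites belong to a single wire, so there are at most $2k\le h$ of them.

Take the rows along the wires as defining rows. Then $G$ is a direct sum of difference matrices of order at most $2k$. By Lemma 4(2), $B_2$ emulates $B_1$ with distortion $b^C$.

**Step 3.** A point in a footprint shares a line with the centre $o$ of the star. By (B.3), each point of $\mathcal G'$ thus lies in at most $K(h+1)\cdot3b=h'$ footprints. A footprint has at most $4q^2$ points, and each shares a line with at most $2Kq^2$ points. A star therefore conflicts with at most $8Kh'q^4<q^5$ stars. The greedy colouring succeeds, and its colours are nonzero modulo $p_K$.

Stars of equal colour have disjoint footprints, and the two lines of one star meet only at its centre. Hence the listed lines and deleted points are all distinct.

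Consider a star of colour $a$. Write $c_s$ for the coefficient of the vertical line over $s$, and $w_s$ for that of $\ell(o,s)\times\{a\}$. The deleted points of this star contribute exactly the rows
$$c_s+w_s\quad(s\in S),\qquad c_o+\sum_{s\in S}w_s.$$
Taking the rows $c_s+w_s$ as defining rows gives $G=I$ and recovers the star. Thus $B_3$ emulates $B_2$ with distortion $b^C$.

**The conditions of Lemma 5.** A vertical line outside $\mathcal L$ meets $W$ at most once for each footprint containing its base point, hence in at most $h'$ points.

A horizontal line $\ell\times\{a\}$ outside $\mathcal L$ meets the vertical lines of $\mathcal L$ in at most $h+1$ points. Also, $\ell$ meets at most one footprint of colour $a$. That footprint has at most two lines, each different from $\ell$, which contribute at most two further points. The total is at most $h+3\le h'$.

Every line has more than $q>2Kh'$ points, so (a) holds. For (b), choose $(s,0)$ on the vertical line over $s$. On a horizontal line, choose any point that does not lie over a site, which exists by (B.3).

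Lemma 5 and Lemma 4(1) now show that $P_{\bullet\Omega}$ emulates $A$ with distortion $b^C$. Since $(P_{\bullet\Omega})^\top P_{\bullet\Omega}=P_\Omega$, Lemma 4(3) gives (3.1).

**Density and running time.** By (B.3), at most a fraction $(h+1)/q$ of the vertical lines belong to $\mathcal L$. Each of the others contains at most $h'$ points of $W$. Hence
$$\frac{|\Omega|}N\le\frac{h+1}q+\frac{h'}{q^5}\le\frac1b.$$

The primes are found by a sieve up to $2q^5=b^{O(1)}$. Routing is covered by Lemma 1. The remaining steps list $mb^{O(1)}$ objects and inspect $b^{O(1)}$ neighbours of each, using indices of $O(b)$ bits. This gives the stated running time. ∎

### B.4 Proof of Theorem 2, Proposition 1 and Corollary 1

We first turn a product of layers into a single matrix by keeping the intermediate vectors as variables. This device is standard for fast direct solvers; see for example [9].

**Lemma 6.** *Let $A$ be layered and $0<\delta\le1$. One can compute an $(m,b)$-matrix $\widetilde B$, with $m=O(n\log n)$, $b=O(\log(n/\delta))$ and at most five nonzero entries in each row and column, such that $\widetilde B^\top\widetilde B+\delta I$ preconditions $A^\top A+\delta I$ with factor $O(\log^4n)$. This takes $n(b+\nu)^{O(1)}$ bit operations.*

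*Proof.* Write $A=A_d\cdots A_1$ with $d\ge2$. Let $B$ act on $(z_0,\dots,z_{d-1})$ through the block rows
$$z_j-A_jz_{j-1}\quad(1\le j<d),\qquad A_dz_{d-1}.$$
Then $\|B\|\le2$. The first $d-1$ block rows define the new variables, with $G=I-S$, $\|S\|\le1$ and $S^{d-1}=0$. Thus $\|G^{-1}\|\le d$, and $B$ emulates $A$ with distortion $2d^2$.

Let $m$ bound the dimensions of $B$, and choose $b\ge\max(5,\log_2m)$ with $5\cdot2^{-b}\le\sqrt\delta$. Approximate the nonzero entries of $B$ to within $2^{-b}$ by elements of $2^{-b}\mathbb Z\cap[-1,1]$. The resulting matrix satisfies $\|B-\widetilde B\|\le\sqrt\delta$, so
$$\tfrac13(B^\top B+\delta I)\preceq\widetilde B^\top\widetilde B+\delta I\preceq3(B^\top B+\delta I).$$
Lemma 4(3) completes the proof. ∎

*Proof of Theorem 2.* Put $\delta=1/\kappa$. Apply Lemma 3(1), Lemma 6 and Theorem 1, choosing $m\ge n$ and $b$ as functions of $(n,\kappa)$ alone. We obtain $\Omega$ such that $P_\Omega+\delta I$ preconditions $A^\top A+\delta I$ with factor $\log^{O(1)}(n\kappa)$.

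The matrix $T=(P+\delta I)/2$ satisfies $(2\kappa)^{-1}I\preceq T\preceq I$. Lemma 2 gives the reduction to (P3).

For (P2), let $D_0$ be diagonal, equal to $\delta$ on $\Omega$ and to $1$ elsewhere. Split $z=z'+z''$ into its parts on and off $\Omega$. Then
$$\|Pz\|^2\le2\|Pz'\|^2+2\|z''\|^2,\qquad\|Pz'\|^2\le2\|Pz\|^2+2\|z''\|^2.$$
Hence the quadratic forms of $P+D_0$ and $(P_\Omega+\delta I)\oplus I$ agree within a factor of three. In particular, $P+D_0$ preconditions $P_\Omega+\delta I$ with factor three.

Take $T=P/2$ and $D=D_0/2$. Their sum lies between $(2\kappa)^{-1}I$ and $I$, and Lemma 2 applies again. ∎

*Proof of Proposition 1.* Suppose first that $T$ is circulant. Then $H=A^\top A$, where
$$A=\begin{pmatrix}T^{1/2}\\D^{1/2}\end{pmatrix}\ \text{ in (P2)},\qquad A=(T^{1/2})_{\bullet\Omega}\ \text{ in (P3)}.$$
By Lemma 3(3), $A/\lambda$ is layered for an integer $\lambda=O(\log n)$.

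Put $\delta=1/(\kappa\lambda^2)$. The matrix $A^\top A/\lambda^2+\delta I$ lies between $H/\lambda^2$ and $2H/\lambda^2$. Apply Lemma 6 to $A/\lambda$. The matrix $\widetilde B/5$ defines an instance of (P1) with condition bound $25\kappa\lambda^2$, which preconditions $H/\lambda^2$ with factor $O(\log^4n)$. Lemma 2 gives the claim.

For general $T$, Lemma 3(2) shows that $H/(4n)$ is layered. Indeed, $H$ is either a principal submatrix of $T$ or equal to $(I\ \ I)(T\oplus D)(I\ \ I)^\top$. Repeat the argument with $A=H$, $\lambda=4n$ and $\kappa^2$ in place of $\kappa$.

This solves $H^2x=Hy$. A solution of that system to accuracy $\varepsilon/\kappa$ solves $Hx=y$ to accuracy $\varepsilon$, because $H^2\preceq H\preceq\kappa H^2$. ∎

*Proof of Corollary 1.* Part 1 follows from Theorem 2, whose calls use only circulant $T$. The remaining implications follow from Proposition 1. In part 2, replacing $\kappa$ by $O(n^2\kappa^2)$ changes only logarithmic factors. ∎

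### B.5 Proof of Theorem 3

Put $A'=(A\ \ {-I})$. Replace the occurrences of each variable of $A'$ by a chain of copies, and evaluate each row by a chain of partial sums. This gives a matrix with at most $6n$ rows and columns and at most three nonzero entries in each. It is a $(6n,b)$-matrix for $b=\nu+\lceil\log_26n\rceil$.

Its matrix $G$ is block triangular with two diagonal blocks, both direct sums of difference matrices of order at most $2n$. By Lemma 4(2), it emulates $A'$ with distortion $n^{O(1)}$. Theorem 1 and Lemma 4(1) then give $\Omega$ such that $B=P_{\bullet\Omega}$ emulates $A'$ with distortion $L=(n\nu)^{O(1)}$.

Let $\Theta_1,\Theta_2\subset\Omega$ be the coordinates that $R$ selects for the two column blocks of $A'$. Put $\Omega_j=\Omega\setminus\Theta_j$.

If $z\in\mathbb R^\Omega$ vanishes on $\Theta_1$ or on $\Theta_2$, then $\|Rz\|\le\gamma\|A'Rz\|$, where $\gamma=1+\|A^{-1}\|$. By (2.4),
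$$\|z\|\le\|ERz\|+\|z-ERz\|\le2L^2\gamma\|Bz\|.$$
Therefore
$$P_{\Omega_j}\succeq(2L^2\gamma)^{-2}I,\qquad j=1,2.\tag{B.4}$$

The inequalities (2.4) also show that $\ker P_\Omega=\ker B=E(\ker A')$. The columns of $V=E\binom IA$ form a basis of this space. Since $RE=I$, the rows of $V$ in $\Theta_1$ form $I$, and those in $\Theta_2$ form $A$.

As $\delta\downarrow0$, the matrix $\Pi^\delta=\delta(P_\Omega+\delta I)^{-1}$ tends to the projection $V(V^\top V)^{-1}V^\top$. Jacobi's identity for complementary minors gives
$$\frac{\det(P_{\Omega_2}+\delta I)}{\det(P_{\Omega_1}+\delta I)}=\frac{\det\Pi^\delta_{\Theta_2}}{\det\Pi^\delta_{\Theta_1}}\longrightarrow\frac{\det\big(A(V^\top V)^{-1}A^\top\big)}{\det\big((V^\top V)^{-1}\big)}=(\det A)^2.$$
Together with (B.4), this proves (3.2).

Finally, (B.4) implies
$$0\le\log\det(P_{\Omega_j}+\delta I)-\log\det P_{\Omega_j}\le4NL^4\gamma^2\delta.$$
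The factors of $2\pi$ in the two densities cancel because $|\Omega_1|=|\Omega_2|$. This proves (3.3). ∎

### B.6 Proof of Proposition 2

Let $\delta=1/\kappa$ and $\Omega$ be as in the proof of Theorem 2, and put $Q=\Sigma^{-1}$. The matrix $\Sigma$ commutes with $P$. It equals $\delta I$ on the range of $P$, and its eigenvalues on the kernel of $P$ lie in $[1,K+1]$. Hence
$$\frac{P+\delta I}{K+1}\preceq\delta Q\preceq P+\delta I.$$
Thus $\delta Q_\Omega$ preconditions $P_\Omega+\delta I$ with factor $K+1$. By Lemma 2, it suffices to solve systems in $Q_\Omega$.

We now let $\Omega$ be the *missing* times and $O=\mathbb Z_N\setminus\Omega$ the observed times. The missing fraction is at most $1/b\le1/\log_2n$. Block inversion gives
$$(Q_\Omega)^{-1}y=\Sigma_\Omega y-\Sigma_{\Omega O}\Sigma_O^{-1}\Sigma_{O\Omega}y,\tag{B.5}$$
which requires one solve with $\Sigma_O$.

Suppose that this solve has accuracy $\varepsilon'$. Since $\Sigma_{O\Omega}\Sigma_{\Omega O}\preceq(\Sigma^2)_O\preceq(K+1)\Sigma_O$, the error in (B.5) has Euclidean norm at most $(K+1)\varepsilon'\|y\|$. Since $Q_\Omega\preceq\kappa I$, the relative error in the $Q_\Omega$-norm is at most $(K+1)\kappa\varepsilon'$. Accuracy $\varepsilon'=1/\widetilde O(\kappa)$ is therefore sufficient. The matrix $T=\Sigma/(K+1)$ has condition bound $(K+1)\kappa$, which proves the first statement.

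For the second, note that an $(m,b)$-matrix is also an $(m,b')$-matrix for every integer $b'\ge b$. Apply Theorem 1 with $b'=\max(b,\lceil m^\theta\rceil)$, where $\theta>0$. Then $K\le6+1/\theta$. The bounds on the size, the running time and the number of calls grow by a factor $\widetilde O(n^{C\theta})$, and the required accuracy remains inverse polynomial in $n\kappa$. Taking $\theta=\eta/C$ completes the proof. ∎
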